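# The mountain reaches the heavens: Ihara's question for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, the kernel of the pro-$p$ outer Galois representation of $\mathbb P^1-\{0,1,\infty\}$ cuts out the maximal pro-$p$ extension of $\mathbb Q(\mu_{p^\infty})$ unramified outside $p$. This answers a question of Ihara, previously settled for odd regular primes, and strengthens a theorem of Rasmussen and Tamagawa on Jacobians of cyclic covers. Along the way we prove the McCallum–Sharifi conjecture on cup products of cyclotomic units.

## 1. Introduction

Let $p$ be a prime and $k$ a number field. Following [RT], let 天$(k,p)$ be the maximal pro-$p$ extension of $k(\mu_{p^\infty})$ unramified outside $p$. Let 山$(k,p)$ be the fixed field of the kernel of
$$\Phi\colon G_k\to \operatorname{Out}\bigl(\pi_1^{\text{pro-}p}(\mathbb P^1_{\bar k}-\{0,1,\infty\})\bigr).$$
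One has 山 $\subseteq$ 天, and Ihara [I] asked whether equality holds for $k=\mathbb Q$.

**Previous results.**

* Anderson and Ihara [AI] showed that 山$(\mathbb Q,p)$ is generated by their higher circular $p$-units. They also showed that it contains the $p$-power torsion of the Jacobians of certain curves $y^{p^n}=f(x)$ with very special branch sets.
* Rasmussen and Tamagawa [RT] treated any geometrically irreducible curve $y^{p^n}=f(x)$ whose branch points are 天-rational and whose Jacobian $J$ has good reduction outside $p$. Their main theorem gives the weaker conclusion $k(J[p^\infty])\subseteq$ 天.
* Sharifi [S1], combined with Brown's theorem [B], proved 山$(\mathbb Q,p)$ = 天$(\mathbb Q,p)$ for **odd regular** $p$. To my knowledge this is the best previous result on Ihara's question; see [Is] for a recent account.

**New results.**

**Theorem A.** *For every prime $p$ we have* 山$(\mathbb Q,p)$ = 天$(\mathbb Q,p)$. *For a number field $k$, we have* 山$(k,p)$ = 天$(k,p)$ *if and only if* $k\subset$ 天$(\mathbb Q,p)$.

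**Theorem B.** *Let $C/k$ be a smooth projective geometrically connected curve. Let $C\to\mathbb P^1$ be a finite $k$-morphism whose geometric Galois closure has $p$-power degree. Suppose that the branch points are rational over* 天$(k,p)$ *and that the Jacobian $J$ has good reduction outside $p$. Then* $k(J[p^\infty])\subseteq$ 天$(k,p)$. *If* $k\subset$ 天$(\mathbb Q,p)$, *for example if $k=\mathbb Q$, then* $k(J[p^\infty])\subseteq$ 山$(k,p)$.

The first assertion of Theorem B is an elementary extension of [RT] to non-cyclic covers. The second gives the conclusion of Anderson–Ihara under the hypotheses of Rasmussen–Tamagawa.

**Theorem C.** *Let $p$ be odd and $n\ge1$. Then $H^2(\mathbb Z[\mu_{p^n},1/p],\mathbb Z_p(2))^+$ lies in the $\mathbb Z_p$-span of the cup products $(1-\zeta)\cup(1-\zeta')$ with $\zeta,\zeta'\in\mu_{p^n}-\{1\}$.*

This is the surjectivity conjecture of McCallum and Sharifi [MS], [S2]; see [S4] for its recent status. It was known under additional hypotheses, notably by the work of Fukaya and Kato [FK].

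**Outline.** Section 3 constructs a torsion-free quotient $Z$ of the unramified Iwasawa module whose vanishing implies Theorem A, and shows that many cup products die in $Z$. Section 4 deduces Theorem C from the results of [FK] and Kato's Euler system bound. This kills the odd part of $Z$. Section 5 shows that a nonzero even part would contradict a transcendence theorem of Waldschmidt and Masser.

No conjecture, such as Vandiver's or Greenberg's, is assumed. Apart from classical Iwasawa theory and duality, the results we quote are stated as (M1)–(M3), (F1)–(F5) and (W).

## 2. Generic cohomology classes

Put $K_n=\mathbb Q(\mu_{p^n})$ and $\Omega=$ 天$(\mathbb Q,p)$. Let $G$, $G_n$ and $H$ be the Galois groups of $\Omega$ over $\mathbb Q$, $K_n$ and $K_\infty$. The cyclotomic character $\chi$ identifies $\Gamma=G/H$ with $\mathbb Z_p^\times$. Write $\Gamma=\Delta\times\gamma^{\mathbb Z_p}$ with $\Delta$ finite, and put
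$$t=\gamma-1,\qquad \Lambda=\mathbb Z_p[[\Gamma]]=\mathbb Z_p[\Delta][[t]].$$
We let $g\in G$ act on $\Lambda$ as multiplication by $g^{-1}$. Superscripts $\pm$ refer to complex conjugation, and $C(-,-)$ denotes continuous functions.

A *module* means a finitely generated $\mathbb Z_p$-module with continuous $G$-action. A *lattice* is a torsion-free module, and $M^*$ is its $\mathbb Z_p$-dual. For such coefficients the cohomology of $G_n$ is the étale cohomology of $\mathbb Z[\mu_{p^n},1/p]$ [NSW, §10.4]. Put
$$\mathbf H^i(M)=\varprojlim_n H^i(G_n,M)=H^i(G,M\otimes\Lambda).$$
These groups commute with Tate twists and vanish for $i\neq1,2$. In particular $\mathbf H^2$ is right exact.

The unique prime of $K_n$ above $p$ is principal, so Kummer theory gives
$$X:=\mathbf H^2(\mathbb Z_p(1))\cong\varprojlim_n \mathrm{Cl}(K_n)\otimes\mathbb Z_p .$$
This is zero for $p=2,3$, and is always finitely generated over $\mathbb Z_p$ [FW]. Every simple module is some $\mathbb F_p(i)$. By dévissage and Nakayama's lemma, **$\mathbf H^2(M)$ is finitely generated over $\mathbb Z_p$ for every module $M$.**

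There is a $\Gamma$-equivariant cup product
$$\mathbf H^1(M)\times H^1(H,M')\to\mathbf H^2(M\otimes M').$$
Indeed, modulo $p^j$ a class on $H$ comes from some $G_n$, and its cup product with a norm-compatible sequence is norm-compatible.

Let $\mathbf y\in\mathbf H^1(M)$ and $\kappa\in C(\Gamma,\mathbb Z_p)$. Restricting $\mathbf y$ to $H$ and applying $\kappa\colon\Lambda\to\mathbb Z_p$ gives a class $\mathbf y_\kappa\in H^1(H,M)$. Let $\operatorname{Gen}(M)$ be the span of all these classes, and call its elements *generic*. This construction commutes with Tate twists.

For $\kappa=\chi^{-m}$, the class $\mathbf y_\kappa$ is the restriction of a class in $H^1(G,M(m))$. By the $p$-adic Weierstrass theorem, the functions $\chi^{-m}$ with $m\geq m_0$ span a dense subspace of $C(\Gamma,\mathbb Q_p)$, for any $m_0$. Hence:

**(D)** A $\mathbb Z_p$-linear map from $C(\Gamma,\mathbb Z_p)$ to a lattice is zero if it kills $\chi^{-m}$ for all large $m$.

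**Lemma 2.1.** *The pro-$p$ group $H$ is free. There is a natural $\Gamma$-equivariant exact sequence*
$$0\to\operatorname{Gen}(M)\to H^1(H,M)\xrightarrow{\ \delta\ }\mathbf H^2(M)\to0 .$$
*The functor $\operatorname{Gen}$ preserves surjections, and $t\operatorname{Gen}(M)=\operatorname{Gen}(M)$.*

*Proof.* Let $\mathcal A$ be the $p$-adic completion of $\Lambda[1/t]$. It is flat over $\Lambda$. The residue pairing and Mahler's theorem give an exact sequence, familiar from Colmez's work,
$$0\to\Lambda\to\mathcal A\to \operatorname{Hom}_{\rm cts}(\Lambda,\mathbb Z_p)=C(\Gamma,\mathbb Z_p)\to0 .$$
Tensor with $M$, and compute cohomology using a resolution of $\mathbb Z_p$ by finitely generated projective $\mathbb Z_p[[G]]$-modules. Flatness and Shapiro's lemma give an exact sequence
$$\mathbf H^1(M)\otimes_\Lambda\mathcal A\to H^1(H,M)\to\mathbf H^2(M)\to\mathbf H^2(M)\otimes_\Lambda\mathcal A\to H^2(H,M)\to0 .$$
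The first map has image $\operatorname{Gen}(M)$.

The group $\mathbf H^2(M)$ is killed by a distinguished polynomial, which is a unit in $\mathcal A$. So $\mathbf H^2(M)\otimes\mathcal A=0$. This gives the stated sequence and $H^2(H,\mathbb F_p)=0$. It also shows that $\mathbf H^1(-)\otimes\mathcal A$ is right exact. Finally, $t$ is a unit in $\mathcal A$. ∎

**Lemma 2.2.** *Let $A'\subset A$ and $R$ be compact $\Lambda$-modules, with $A/A'$ and $R$ finitely generated over $\mathbb Z_p$. A $\Gamma$-equivariant $\mathbb Z_p$-bilinear pairing $A\times\operatorname{Gen}(M)\to R$ that kills $A'$ is zero.*

*Proof.* The image of $\operatorname{Gen}(M)$ in $\operatorname{Hom}_{\mathbb Z_p}(A/A',R)$ is finitely generated over $\mathbb Z_p$, and $t$ acts surjectively on it. It is zero by Nakayama's lemma. ∎

## 3. The obstruction module

Let $\mathcal G$ be the Tannaka group over $\mathbb Q_p$ of mixed Tate motives over $\mathbb Z$, formed with the $p$-adic realization. We use the following facts.

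**(M1)** [DG] We have $\mathcal G\cong U\rtimes\mathbb G_m$, where $U$ is free pro-unipotent with one generator in each degree $3,5,7,\dots$. Realization gives a continuous homomorphism $\rho\colon G\to\mathcal G(\mathbb Q_p)$ lifting $\chi$.

**(M2)** ([So]; also [DF] for $p=2$) For $m\ge2$, realization is an isomorphism
$$\operatorname{Ext}^1_{\mathcal G}(\mathbb Q_p,\mathbb Q_p(m))=K_{2m-1}(\mathbb Z)\otimes\mathbb Q_p\xrightarrow{\sim} H^1(G,\mathbb Q_p(m)).$$

**(M3)** [B] The group $\mathcal G$ acts faithfully on the unipotent fundamental groupoid of $\mathbb P^1-\{0,1,\infty\}$ with the standard tangential base points at $0$ and $1$.

Put $N=\ker\rho\subset H$. **Our goal is to prove $N=1$.**

A *Tate representation* is a finite-dimensional representation of $\mathcal G$. A *Tate lattice* is a $G$-stable lattice in one. Call a lattice *admissible* if $N$ acts trivially on it.

The image of $\rho$ is Zariski dense. Otherwise its closure would meet $U$ in a subgroup that dies in some quotient $\mathbb Q_p(m)$ of $U^{\rm ab}$. The corresponding nonzero extension would then split over $G$, contrary to (M2).

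**Lemma 3.1.**

1. *If $V$ is a Tate representation and $m$ is large, every class in $H^1(G,V(m))$ comes from $\operatorname{Ext}^1_{\mathcal G}(\mathbb Q_p,V(m))$.*
2. *$C(G/N,\mathbb Z/p^j)$ is a directed union of modules $T/p^jT$ with $T$ a Tate lattice.*

*Proof.* (1) Choose $m$ so that every composition factor of $V(m)$ is $\mathbb Q_p(i)$ with $i\ge2$. Induct on the dimension, using (M2) and the right exactness of $\operatorname{Ext}^1_{\mathcal G}(\mathbb Q_p,-)$, which follows from (M1).

(2) The coordinate ring of $\mathcal G$ embeds in $C(G/N,\mathbb Q_p)$ and separates points. It is therefore dense, by the $p$-adic Stone–Weierstrass theorem. Take $T=V\cap C(G/N,\mathbb Z_p)$, where $V$ runs through its finite-dimensional subrepresentations. ∎

Let $\mathcal O$ be the coordinate ring of $\mathcal G/\mathbb G_m\cong U$. It is an injective representation of $\mathcal G$, and every Tate representation embeds in a finite sum of twists of $\mathcal O$. Since $\mathcal O$ is the graded dual of a free associative algebra, there is an exact sequence
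$$0\to\mathbb Q_p\to\mathcal O\to\bigoplus_{m=3,5,7,\dots}\mathcal O(-m)\to0. \tag{3.1}$$
The finite-dimensional subrepresentation $\mathcal O_j$ spanned by degrees at most $j$ maps into $\bigoplus_m\mathcal O_{j-m}(-m)$.

Extend $\mathbf H^2$ to $\mathbb Q_p$-representations by inverting $p$, and to their unions by direct limits. Define
$$Z=\operatorname{im}\bigl(X=\mathbf H^2(\mathbb Z_p(1))\to\mathbf H^2(\mathcal O(1))\bigr).$$
This is a $\Lambda$-module quotient of $X$, free of finite rank over $\mathbb Z_p$.

**Proposition 3.2.**

1. *Let $T$ be a Tate lattice and $u\in H^1(H,T)$. If $\delta u$ dies in $\mathbf H^2(V)$ for some Tate representation $V\supset T$, then $u|_N=0$.*
2. *If $Z=0$, then $N=1$.*

*Proof.* (1) Replace $T$ by a lattice in $V$ containing it, and multiply $u$ by a power of $p$. We may then assume $\delta u=0$, so it suffices to treat $u=\mathbf y_\kappa$. For $\sigma\in N$, Lemma 3.1(1) shows that $\kappa\mapsto\mathbf y_\kappa(\sigma)$ kills $\chi^{-m}$ for large $m$. Apply (D).

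(2) If $Z=0$, then (3.1) induces an injection $\mathbf H^2(\mathcal O)\to\bigoplus_m\mathbf H^2(\mathcal O)(-m)$. By induction on $j$, the image of $\mathbf H^2(\mathcal O_j)$ in $\mathbf H^2(\mathcal O)$ is zero. Thus $\mathbf H^2(\mathcal O)=0$.

By (1), every class in $H^1(H,T)$ now vanishes on $N$, for every Tate lattice $T$. Since $H$ is free, classes in $H^1(H,T/pT)$ lift to $T$, so they also vanish on $N$. By Lemma 3.1(2), the same holds for $H^1(H,C(G/N,\mathbb F_p))$.

But Shapiro's isomorphism $H^1(G,C(G/N,\mathbb F_p))\cong H^1(N,\mathbb F_p)$ factors through this restriction. Hence $H^1(N,\mathbb F_p)=0$, and the pro-$p$ group $N$ is trivial. ∎

This already proves $N=1$ for $p=2,3$.

**Proposition 3.3.** *Let $M$ be an admissible lattice, $x\in\mathbf H^1(M)$ and $y\in\operatorname{Gen}(M^*(1))$. Then $x\cup y\in X$ maps to zero in $Z$.*

*Proof.* First let $M$ be a Tate lattice. By (D), we may assume that $y$ is the restriction of a class in $H^1(G,M^*(1+m))$ with $m$ large. This class defines an extension
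$$0\to\mathbb Z_p(1)\to W\to M(-m)\to0,$$
and $W$ is a Tate lattice by Lemma 3.1(1). Up to sign, $x\cup y$ is the image of $x$ under the connecting map, so it dies in $\mathbf H^2(W)$. By injectivity of $\mathcal O(1)$, the map $\mathbb Z_p(1)\to\mathcal O(1)$ extends to $W$. Hence $x\cup y$ dies in $Z$.

Now let $M$ be admissible, and fix $j$. Lemma 3.1(2) gives an embedding $\iota\colon M/p^j\to T/p^j$ with $T$ a Tate lattice. The dual map $T^*(1)\to M^*(1)/p^j$ is onto, so $y \bmod p^j$ lifts to some $\tilde y\in\operatorname{Gen}(T^*(1))$. In $X/p^j$ we have $x\cup y=\iota(x)\cup\tilde y$.

By the first case, the pairing
$$\mathbf H^1(T/p^j)\times\operatorname{Gen}(T^*(1))\to Z/p^j$$
kills the image of $\mathbf H^1(T)$. The quotient by this image embeds in $\mathbf H^2(T)$, so the pairing is zero by Lemma 2.2. As $j$ is arbitrary, the result follows. ∎

## 4. Proof of Theorem C

Let $p$ be odd and let $\omega$ be the Teichmüller character. For an even character $\theta$ of $\Delta$, with idempotent $e_\theta$, put
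$$\Lambda_\theta=e_\theta\Lambda,\qquad Y=H^2(G,\Lambda_\theta(2))=e_\theta (X(1)),\qquad\psi=\omega^2\theta^{-1}.$$
We may assume $Y\ne0$. Since $H^2(\mathbb Z[1/p],\mathbb F_p(i))=0$ for $i=0,2$, this forces $\theta\neq1,\omega^2$ and $p\ge5$.

By [MW], the characteristic ideal of $Y$ is generated by the Kubota–Leopoldt series $\xi\in\Lambda_\theta$. Let $\lambda$ be its Weierstrass degree.

Write $e_1\Lambda=\mathbb Z_p[[s]]$. For a compact Galois module $A$, put $A[[s]]=A\hat\otimes\mathbb Z_p[[s]]$ with the diagonal action. Its cohomology is Iwasawa cohomology over the cyclotomic $\mathbb Z_p$-extension.

### 4.1. Quoted results

Let $(\mathfrak h,\mathfrak m)$ be the Eisenstein $\theta$-component of Hida's cuspidal Hecke algebra of tame level one, and let $I$ be its Eisenstein ideal. Let $\mathcal T$ be the corresponding component of $\varprojlim_n H^1(X_1(p^n)_{\bar{\mathbb Q}},\mathbb Z_p(1))$.

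Statements (F1) and (F2) are due to Hida, Mazur–Wiles, Ohta and Sharifi. Statements (F3) and (F4) are due to Fukaya and Kato [FK]. For the integral forms used here see [S3], especially §2 and §5.3.

**(F1)** The algebra $\mathfrak h$ is finite free over $\Lambda_\theta$, and $\mathfrak h/I=\Lambda_\theta/\xi$. Its specializations $\mathfrak h\to E_f$ at ordinary weight two newforms $f$ of $p$-power level are jointly injective, where $E_f$ is the $p$-adic coefficient field. The space $\mathcal T_f=\mathcal T\otimes_{\mathfrak h}E_f$ is the two-dimensional representation attached to $f$.

Put $\eta=U_p-1\in I$. As $\theta\ne1$, each $a_p(f)$ has complex absolute value $\sqrt p$. So $\eta$ is nonzero in every $E_f$, and is not a zero divisor.

**(F2)** We have $\mathcal T^-\cong\mathfrak h$ and $B:=\mathcal T^+\cong\operatorname{Hom}_{\Lambda_\theta}(\mathfrak h,\Lambda_\theta)$. Locally at $p$, there is an unramified quotient $\mathcal T_{\rm quo}\cong B$ of $\mathcal T$ on which Frobenius acts as $U_p$. There is an exact sequence of $\mathfrak h[G]$-modules
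$$0\to P\to\mathcal T/I\mathcal T\to(\Lambda_\theta/\xi)(1)\to0 .$$
Here $G$ acts trivially on $P$, and $P$ maps isomorphically onto $\mathcal T_{\rm quo}/I\mathcal T_{\rm quo}$.

**(F3)** Beilinson–Kato elements define $\mathfrak h$-linear maps
$$z\colon B\to H^1(G,\mathcal T(1)[[s]]),\qquad z^\sharp\colon B\to H^1(G,\mathcal T(1)),$$
with $z|_{s=0}=\eta z^\sharp$ up to a unit. The composite
$$B\xrightarrow{z^\sharp}H^1(G,\mathcal T(1))\to H^1(G,(\Lambda_\theta/\xi)(2))\xrightarrow{\partial}Y,$$
where $\partial$ is the connecting map, is Sharifi's map $\varpi$ up to a unit. At level $p^n$, the values of $\varpi$ lie in the span of the cup products in Theorem C.

**(F4)** For compact unramified local Galois modules $A$ there is a functorial $\mathbb Z_p[[s]]$-linear Coleman map
$$\operatorname{Col}\colon H^1(\mathbb Q_p,A(1)[[s]])\to s^{-1}D(A)[[s]],$$
where $D(A)=(A\hat\otimes W(\bar{\mathbb F}_p))^{\mathrm{Fr}=1}$ is exact in $A$. For $A=\mathcal T_{\rm quo}$ and a suitable identification $D(A)\cong B$, the map $\operatorname{Col}\circ z$ is multiplication by some $\alpha\in\mathfrak h[[s]]$. The reduction of $s\alpha$ in $\mathbb F_p[[s]]$ vanishes to order exactly $\lambda$.

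The last assertion comes from the Eisenstein congruence for the two-variable $p$-adic $L$-function: modulo $I$, the series $s\alpha$ is a unit times the translate of $\xi$ by the cyclotomic variable.

**(F5)** Let $R_f=\mathcal O_{E_f}[[s]][1/p]$. For $x\in B$, the specialization of $z(x)$ is divisible in $H^1(G,\mathcal T_f(1)\otimes_{E_f}R_f)$ by a generator of the characteristic ideal of $H^2(G,\mathcal T_f(1)\otimes_{E_f}R_f)$.

This is Kato's theorem [K, Theorem 12.5(3)]. It applies because $z$ specializes to Kato's zeta elements by its construction [FK, §3]. The local $H^2$ term in Kato's inequality vanishes here, since $a_p(f)\neq1$. As $p$ is inverted, no residual irreducibility is required.

The group $Y$ surjects onto the $\theta$-part of $H^2(G_n,\mathbb Z_p(2))$. So **it suffices to prove that $\varpi$ is surjective.** We do this by finding a formula for $z$, in the spirit of Kato's determinant formulation of the main conjecture.

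### 4.2. An explicit complex

Lift $\Delta$ to a subgroup of $G$ containing complex conjugation. A minimal projective resolution of $\mathbb Z_p$ over $\mathbb Z_p[[G]]$ gives a complex $C^\bullet(A)$ computing $H^*(G,A)$. It is exact and functorial in $A$, and
$$C^i(A)=\bigoplus_\phi (e_\phi A)^{h^i(\phi)},\qquad h^i(\phi)=\dim H^i(G,\mathbb F_p(\phi)),$$
where $\phi$ runs through the characters of $\Delta$.

For $\phi=\omega$, Kummer theory gives $(h^0,h^1,h^2)=(0,1,0)$, and $H^1$ is generated by the class of $p$. For the nontrivial even character $\psi$, the Euler characteristic formula gives $(0,r,r)$ for some $r$. Thus, in degrees $1$ and $2$,
$$C^\bullet(\Lambda_\theta(2))=[\Lambda_\theta^r\xrightarrow{\Theta_0}\Lambda_\theta^r],\qquad C^\bullet(\mathcal T(1))=[B\oplus\mathfrak h^r\xrightarrow{d}\mathfrak h^r].$$
Here $\operatorname{coker}\Theta_0=Y$, so $\det\Theta_0$ is a unit times $\xi$. We use a generator of $\mathcal T^-$ lifting $1\in\Lambda_\theta/\xi$.

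**Lemma 4.1.** *The complement $\mathfrak h^r$ of $B$ in $C^1(\mathcal T(1))$ can be chosen so that some $\mathfrak h$-linear map $b\colon\mathfrak h^r\to B$ satisfies $b(d(x,y))=\eta x$ for all $(x,y)\in B\oplus\mathfrak h^r$.*

*Proof.* Give $R_0=\mathbb Z_p[[\eta]]$ the unramified action with Frobenius $1+\eta$. The groups $H^i(\mathbb Q_p,\mu_p)$ have dimensions $0,2,1$, and local duality gives $H^2(\mathbb Q_p,R_0(1))=R_0/\eta$. So, in suitable bases, the minimal local complex of $R_0(1)$ is
$$R_0^2\xrightarrow{(\eta,\,0)}R_0 .$$
Tensoring with a compact $R_0$-module $A$ gives the local complex of $A(1)$.

On $H^1(\mathbb Q_p,\mu_p)=\mathbb F_p^2$, the first coordinate is the connecting map for $\mathbb F_p[\eta]/\eta^2$. This is cup product with a nontrivial unramified character, so it is nonzero on the class of $p$.

A comparison of resolutions gives a restriction map from the global to the local complex, natural in the coefficients. Compose it with $\mathcal T\to\mathcal T_{\rm quo}$, and take the first coordinate in degree $1$. We obtain maps
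$$o\colon C^1(\mathcal T(1))\to\mathcal T_{\rm quo},\qquad b\colon C^2(\mathcal T(1))\to\mathcal T_{\rm quo},\qquad bd=\eta\, o .$$
By (F2), $B/\mathfrak mB=C^1((P/\mathfrak mP)(1))=H^1(G,\mu_p)\otimes P/\mathfrak mP$. The previous paragraph then shows that $o|_B$ is bijective modulo $\mathfrak m$. So $o|_B$ is surjective, and it is bijective because $\mathcal T_{\rm quo}\cong B$.

Identify $\mathcal T_{\rm quo}$ with $B$ by $o|_B$, and take $\ker o$ as the complement. ∎

We give this complement the basis coming from $C^1(\mathcal T(1))/B=\mathfrak h^r$. Put $R=\mathfrak h[[s]]$, and write the differential of $C^\bullet(\mathcal T(1)[[s]])$ as
$$B[[s]]\oplus R^r\to R^r,\qquad (x,y)\mapsto v(x)+\Theta y .$$
By (F2),
$$v\equiv0 \pmod I,\qquad \Theta(0)\equiv\Theta_0\pmod I .$$
Modulo $\mathfrak m$, the matrix $\Theta$ is the differential for $\mathbb F_p(\psi)[[s]]\cong\Lambda_\theta(2)/p$. Hence $\det\Theta$ has Weierstrass degree $\lambda$, and in particular is not a zero divisor.

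Since $C^0=0$, classes in $H^1$ are the same as cocycles. Using the adjugate matrix, define a cocycle
$$z_0(x)=\bigl(\det\Theta\cdot x,\ -\operatorname{adj}(\Theta)\,v(x)\bigr),\qquad x\in B .$$

**Proposition 4.2.** *We have $z=uz_0$ for some $u\in R^\times$.*

*Proof.* By (F2), $\operatorname{End}_{\mathfrak h}(B)=\mathfrak h$. So the first component of $z(x)$ is $ax$ for some $a\in R$ independent of $x$. A cocycle is determined by its first component, because $\Theta$ is injective.

Specialize at $f$. The complex becomes $R_f^{1+r}\to R_f^r$ over the principal ideal domain $R_f$, and $\det\Theta\neq0$. Its kernel is generated by a primitive vector $e$. Choose $x$ generating $B\otimes_{\mathfrak h} E_f$. The entries of $z_0(x)$ are the signed maximal minors of the differential. Hence $z_0(x)=ge$, where $g$ generates the characteristic ideal of the cokernel. By (F5), $z(x)\in R_f\,z_0(x)$. Thus $\det\Theta$ divides $a$ in $R_f$.

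Weierstrass division gives $a=u\det\Theta+a'$, with $u\in R$ and $a'\in\mathfrak h[s]$ of degree less than $\lambda$. Every specialization of $a'$ is zero, so $a'=0$ by (F1). Therefore $z=uz_0$.

Now reduce modulo $\mathfrak m$. As $\bar v=0$, the element $(\bar x,0)$ is a cocycle, and
$$\bar z(x)=\bar u\det\bar\Theta\cdot(\bar x,0).$$
Take $\bar x\neq 0$ and apply $s\operatorname{Col}$ for $\mathcal T_{\rm quo}/\mathfrak m\mathcal T_{\rm quo}$. By (F4), $\bar u\det\bar\Theta$ divides $s\bar\alpha$ in $\mathbb F_p[[s]]$. Both $\det\bar\Theta$ and $s\bar\alpha$ vanish to order $\lambda$, so $u$ is a unit. ∎

### 4.3. Surjectivity of $\varpi$

Set $s=0$, and keep the names $v$ and $\Theta$. Lemma 4.1 says that $b\Theta=0$ and $bv=\eta$. We claim that
$$\det\Theta=0,\qquad \operatorname{adj}(\Theta)\,v(b(y))=\eta\operatorname{adj}(\Theta)\,y\quad(y\in\mathfrak h^r). \tag{4.1}$$

Since $\mathfrak h$ is reduced, we may check this over each field factor of its total ring of fractions. There $b$ is a nonzero linear form, because $bv=\eta\ne0$. So $\det\Theta=0$.

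Moreover $\operatorname{adj}(\Theta)$ kills $\ker b$. Indeed, if $\Theta$ has rank $r-1$ then $\ker b=\operatorname{im}\Theta$, and otherwise $\operatorname{adj}(\Theta)=0$. Since $v(b(y))-\eta y\in\ker b$, this proves (4.1).

Combine (4.1) with Proposition 4.2 and (F3), and cancel $\eta$. Up to a unit independent of $y$, we get
$$z^\sharp(b(y))=(0,\operatorname{adj}(\Theta)\,y).$$
For $y\in\Lambda_\theta^r$, the right side maps to the cocycle $\operatorname{adj}(\Theta_0)y \bmod \xi$ in $C^1((\Lambda_\theta/\xi)(2))$. The connecting map $\partial$ sends this to the class of
$$\xi^{-1}\Theta_0\operatorname{adj}(\Theta_0)\,y=(\det\Theta_0/\xi)\,y$$
in $Y=\operatorname{coker}\Theta_0$. As $\det\Theta_0/\xi$ is a unit, $\varpi$ is surjective. This proves Theorem C. ∎

## 5. The obstruction vanishes

Suppose, for a contradiction, that $Z\ne0$. Then $p\ge5$.

### 5.1. The odd part

For $\zeta\in\mu_p-\{1\}$, the number $1-\zeta$ is the first term of a norm-compatible sequence $\mathbf c(\zeta)\in\mathbf H^1(\mathbb Z_p(1))$. Its Kummer class on $H$ is $\mathbf c(\zeta)_\kappa$, where $\kappa$ is the indicator function of $\operatorname{Gal}(K_\infty/K_1)$. So this class is generic. Since $p=\prod_\zeta(1-\zeta)$, Proposition 3.2(1) shows that
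$$N\text{ fixes every }p\text{th root of }p. \tag{5.1}$$

**Lemma 5.1.** *We have $Z^-=0$, and every $u\in H^1(H,\mathbb Z_p)^+$ vanishes on $N$.*

*Proof.* By Proposition 3.3, the elements $\mathbf c(\zeta)\cup(1-\zeta')\in X(1)$ die in $Z(1)$. By Theorem C, the span of their images in $X(1)/tX(1)=H^2(G_1,\mathbb Z_p(2))$ contains the plus part. Nakayama's lemma gives $Z(1)^+=0$, that is, $Z^-=0$.

For $u$ as stated, $\delta u$ lies in $X^-(-1)$, so it dies in $\mathbf H^2(\mathcal O)$. Apply Proposition 3.2(1). ∎

### 5.2. Local invariants

Fix an embedding $\bar{\mathbb Q}\subset\bar{\mathbb Q}_p$, and let $H_p$ be the absolute Galois group of $\mathbb Q_p(\mu_{p^\infty})$. Call a module $S$ *split* if $H_p$ acts trivially on it. For split $S$, local duality and the Poitou–Tate sequence give a natural exact sequence
$$\mathbf H^2(S(1))\xrightarrow{\ \rm inv\ }S\to S_H\to0 . \tag{5.2}$$

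Let $L/K_\infty$ be the maximal unramified abelian pro-$p$ extension, with group $X'$. By class field theory, $X'\cong X$ and the prime above $p$ splits completely in $L$. Thus $\operatorname{Gal}(L/\mathbb Q)=X'\rtimes\Gamma$, with $\Gamma$ the decomposition group. So $G$ acts on $X'$ by affine transformations: $H$ acts by translations, and the decomposition group fixes $0$.

Let $E'=\mathbb Z_p\oplus X'$, with the linear $G$-action that makes $a\mapsto(1,a)$ equivariant. This is a split module and an extension of $\mathbb Z_p$ by $X'$.

By (5.2), the map $\operatorname{inv}\colon\mathbf H^2(E'(1))\to E'$ has image $X'$. It kills the image of $\mathbf H^2(X'(1))$, again by (5.2), since $H$ acts trivially on the submodule $X'$. It therefore induces a $\Gamma$-equivariant surjection $X\to X'$. This is bijective, as the two sides are isomorphic finitely generated $\mathbb Z_p$-modules.

Use this bijection to regard $Z$ as a quotient of $X'$, with the induced affine action. Let $E=\mathbb Z_p\oplus Z$ be the corresponding quotient of $E'$. By construction,
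$$\operatorname{inv}\text{ on }\mathbf H^2(E(1))\text{ is the composite }\ \mathbf H^2(E(1))\to X\to Z\subset E . \tag{5.3}$$
Since $Z=Z^+$, Lemma 5.1 shows that the translation map $H\to Z$ kills $N$. Hence $E$ is admissible.

For a lattice $M$, put $\mathbf H^1_p(M)=\varprojlim_nH^1(\mathbb Q_p(\mu_{p^n}),M)$. By local duality this group depends only on the $H_p$-module $M$. So $\mathbf H^1_p(M\otimes S)=\mathbf H^1_p(M)\otimes S$ for every split lattice $S$.

Local cup product gives a pairing
$$\mathbf H^1_p(M)\times H^1(H,M^*(1))\to\mathbb Z_p .$$
Its left kernel is the image $\operatorname{loc}\mathbf H^1(M)$ of the global classes. This follows from Poitou–Tate duality, because classes in $H^1(H,M^*(1)/p^j)$ lift to $M^*(1)$.

Let $\mathcal L(M)\subset\mathbf H^1_p(M)$ be the annihilator of $\operatorname{Gen}(M^*(1))$. By Lemma 2.1,
$$\mathcal L(M)/\operatorname{loc}\mathbf H^1(M)\hookrightarrow\operatorname{Hom}(\mathbf H^2(M^*(1)),\mathbb Z_p). \tag{5.4}$$
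In particular this quotient is finitely generated over $\mathbb Z_p$.

**Proposition 5.2.** *Let $S=\mathbb Z_p[Z/pZ]$ be the permutation lattice for the affine action. For every admissible lattice $M$,*
$$\operatorname{loc}\mathbf H^1(M\otimes S)\subset\mathcal L(M)\otimes S .$$

*Proof.* For a split module $S'$, consider the pairing
$$\mathbf H^1(M\otimes S')\times\operatorname{Gen}(M^*(1))\to S',\qquad(x,y)\mapsto\operatorname{inv}(x\cup y).$$
Call $S'$ *null* if this pairing is zero for all admissible $M$. For a lattice $S'$, this means that $\operatorname{loc}\mathbf H^1(M\otimes S')\subset\mathcal L(M)\otimes S'$. We must show that $S$ is null.

Submodules of null modules are null by naturality. Quotients are null by Lemma 2.2, since the cokernel of the induced map on $\mathbf H^1$ embeds in an $\mathbf H^2$.

The lattice $E$ is null by (5.3) and Proposition 3.3. So the local pairing
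$$\mathcal L(M\otimes E)\times\operatorname{Gen}(M^*(1))\to E$$
kills $\operatorname{loc}\mathbf H^1(M\otimes E)$. By (5.4) and Lemma 2.2 it is zero, which means
$$\mathcal L(M\otimes E)\subset\mathcal L(M)\otimes E .$$
Since $E$ is admissible, we can iterate and obtain $\mathcal L(M\otimes E^{\otimes k})\subset\mathcal L(M)\otimes E^{\otimes k}$. Hence every $E^{\otimes k}$ is null.

The equivariant map $\mathbb Z_p[[Z]]\to E^{\otimes k}$ given by $[a]\mapsto(1,a)^{\otimes k}$ sends a measure to its moments of degree at most $k$. Its image $S_k$ is null.

Fix $j$. By Mahler's theorem, for large $k$ every function $Z/pZ\to\mathbb Z_p$ is congruent modulo $p^j$ to a polynomial function on $Z$ of degree at most $k$, with coefficients in $\mathbb Q_p$. So $S/p^jS$ is a quotient of $S_k$, and is null. As $j$ is arbitrary, $S$ is null. ∎

### 5.3. An upper bound for a $p$-adic rank

Let $F$ be the fixed field of the stabilizer of $0\in Z/pZ$. Its degree is $q=|Z/pZ|\ge p$. The decomposition group fixes $0$, so $F\subset\mathbb Q_p$. Each complex conjugation acts on $Z$ as an affine involution with trivial linear part, hence trivially. So $F$ is totally real.

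Put $k_n=K_n(p^{1/p})$ and $F_n=Fk_n$. The extension $\mathbb Q_p(p^{1/p})/\mathbb Q_p$ is not Galois, so $k_n\mathbb Q_p$ has degree $p\varphi(p^n)$ over $\mathbb Q_p$. It follows that
$$\Pi:=\operatorname{Gal}(F_n/F)=\operatorname{Gal}(k_n\mathbb Q_p/\mathbb Q_p)=\operatorname{Gal}(k_n/\mathbb Q).$$
Let $r_n$ be the dimension of the $\mathbb Q_p$-span of $\log_p\mathcal O_{F_n}^\times$ in $k_n\mathbb Q_p$.

**Lemma 5.3.** *As $n\to\infty$, we have $r_n\le\frac p2\,\varphi(p^n)+O(1)$.*

*Proof.* The lattice $M=\operatorname{Ind}_{\mathbb Q(p^{1/p})}^{\mathbb Q}\mathbb Z_p(1)$ is admissible by (5.1). Localizing and taking the coefficient of $[0]\in S$ gives a map
$$H^1(G_n,M\otimes S)\to H^1(\mathbb Q_p(\mu_{p^n}),M).$$
By Shapiro's lemma and Kummer theory, this is the natural map from $\mathcal O_{F_n}[1/p]^\times\otimes\mathbb Z_p$ to the $p$-adic completion of $(k_n\mathbb Q_p)^\times$. Its rank is at least $r_n$.

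The cokernel of $\mathbf H^1(M\otimes S)\to H^1(G_n,M\otimes S)$ embeds in $\mathbf H^2(M\otimes S)$, so it has bounded rank. By Proposition 5.2, $r_n$ is therefore at most $O(1)$ plus the rank of the image of $\mathcal L(M)$ at level $n$. By (5.4), this is at most $O(1)$ plus the rank of
$$H^1(G_n,M)=\mathcal O_{k_n}[1/p]^\times\otimes\mathbb Z_p,$$
which is $p\varphi(p^n)/2$. ∎

### 5.4. A lower bound from transcendence

We use the $p$-adic Waldschmidt–Masser theorem [W]; see [D] for this formulation and a proof.

**(W)** Consider a $d\times l$ matrix whose entries are $\mathbb Q$-linear combinations of $p$-adic logarithms of algebraic units. Suppose its rank is less than $dl/(d+l)$. Then, after invertible rational row and column operations, it has a $d'\times l'$ zero block with $d'/d+l'/l>1$.

**Lemma 5.4.** *We have $r_n\ge\frac q{q+2}(p-1)\varphi(p^n)$.*

*Proof.* Let $\Sigma=\operatorname{Gal}(F_n/FK_n)$, a normal subgroup of $\Pi$ of order $p$. Put
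$$e=1-\tfrac1p\sum_{\sigma\in \Sigma}\sigma,\qquad A=e\,\mathbb Q[\Pi],\qquad V=e(\mathcal O_{F_n}^\times\otimes\mathbb Q).$$
The algebra $A$ is semisimple of dimension $d=(p-1)\varphi(p^n)$.

Let $c_1,\dots,c_q\in\Pi$ be complex conjugations at the real places of $F$. Dirichlet's unit theorem gives $V\cong\bigoplus_iA(1+c_i)$. Each $c_i$ inverts $\Sigma$, so it permutes the nontrivial characters of $\Sigma$ without fixed points. It therefore has trace zero on every right $A$-module. For each idempotent $\varepsilon\in A$ we deduce
$$\dim \varepsilon V=\tfrac q2\dim \varepsilon A=\tfrac q2\dim A\varepsilon .$$
In particular $l:=\dim V=qd/2$.

Consider the matrix of the pairing $A\times V\to\bar{\mathbb Q}_p$ given by $(a,v)\mapsto\log_p(av)$. Its rank is at most $r_n$. Indeed, $\Pi$ acts $\mathbb Q_p$-linearly on $k_n\mathbb Q_p$ and commutes with $\log_p$, so every $\mathbb Q_p$-linear relation among the $\log_p v$ gives a relation among the columns.

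Suppose that subspaces $A'\subset A$ and $V'\subset V$ are orthogonal. A global unit with zero $p$-adic logarithm is a root of unity, so $A'V'=0$. Write the left ideal $AA'$ as $A\varepsilon$ with $\varepsilon$ idempotent. Then $\varepsilon V'=0$, and so
$$\dim V'\le l-\dim \varepsilon V\le l-\tfrac q2\dim A'.$$
This says that $\dim A'/d+\dim V'/l\le1$. By (W), the rank is at least $dl/(d+l)=dq/(q+2)$. ∎

Since $q\ge p\ge5$,
$$\frac{q(p-1)}{q+2}\ \ge\ \frac{p(p-1)}{p+2}\ >\ \frac p2 .$$
Lemmas 5.3 and 5.4 thus contradict each other for large $n$. Hence $Z=0$, and Proposition 3.2(2) gives **$N=1$ for every prime $p$.**

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* Let $\pi$ be the geometric pro-$p$ fundamental group of $\mathbb P^1-\{0,1,\infty\}$ at the tangential base point $\overrightarrow{01}$. It is free on the standard loops $x,y$. An element $\sigma\in G_{\mathbb Q}$ acts by
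$$x\mapsto x^{\chi(\sigma)},\qquad y\mapsto f_\sigma^{-1}y^{\chi(\sigma)}f_\sigma,$$
where $f_\sigma\in[\pi,\pi]$ describes its action on the straight path from $0$ to $1$.

Suppose this automorphism is inner. Then $\chi(\sigma)=1$. The centralizers of $x$ and $y$ are $x^{\mathbb Z_p}$ and $y^{\mathbb Z_p}$, so $f_\sigma\in y^{\mathbb Z_p}x^{\mathbb Z_p}$. Abelianizing gives $f_\sigma=1$.

Thus $\sigma$ acts trivially on the fundamental groupoid, and $\rho(\sigma)=1$ by (M3). Since $N=1$, the element $\sigma$ fixes $\Omega$. This proves 山$(\mathbb Q,p)=\Omega$.

For general $k$ it follows that 山$(k,p)=k\Omega$. If $k\subset\Omega$, then 天$(k,p)=\Omega$, because $\Omega$ has no nontrivial pro-$p$ extension unramified outside $p$.

Conversely, suppose 天$(k,p)=k\Omega$. Put $k'=k(\mu_{2p})$ and $k''=k'\cap\Omega$. Then $\operatorname{Gal}(k\Omega/k')\cong\operatorname{Gal}(\Omega/k'')$. These are the Galois groups of the maximal pro-$p$ extensions of $k'$ and $k''$ unramified outside $p$. Their Euler characteristics are $-[k':\mathbb Q]/2$ and $-[k'':\mathbb Q]/2$. Hence $k'=k''$, and $k\subset\Omega$. ∎

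*Proof of Theorem B.* Put $\Omega_k=$ 天$(k,p)$. Let $Y\subset\mathbb P^1$ be the complement of the branch locus, and let $\pi$ now be its geometric pro-$p$ fundamental group.

The Frattini quotient of $\pi$ is generated by the inertia groups at the branch points. These points and $\mu_p$ are rational over $\Omega_k$, so $\pi_1(Y_{\Omega_k})$ acts trivially on that quotient. Its image in $\operatorname{Aut}(\pi)$ is therefore a pro-$p$ group.

Let $C^\circ$ be the preimage of $Y$ in $C$. By the hypothesis on the Galois closure, the geometric pro-$p$ fundamental group of $C^\circ$ is an open subgroup of $\pi$. It has $T_pJ$ as a quotient. So $\pi_1(C^\circ_{\Omega_k})$, and hence $G_{\Omega_k}$, acts on $T_pJ$ through a pro-$p$ group.

By good reduction this action is unramified outside $p$. It is then trivial by maximality of $\Omega_k$. This proves the first assertion, and the second follows from Theorem A. ∎
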